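\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{cor}[teo]{Corollary}
\newtheorem{defn}[teo]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[teo]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\Gr}{\mathsf{Gr}}
\newcommand{\tor}{\mathsf{T}_g}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hg}{\operatorname{Hg}}
\newcommand{\lie}{\mathfrak{g}}

\begin{document}

\title{On the CM factors of Jacobians}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study Coleman's finiteness problem for Jacobians that have a large isogeny factor with complex multiplication, the complementary factor being arbitrary. Let $q\geq 44$. We show that only finitely many isogeny classes of Weyl CM abelian varieties of dimension $q$ are factors of Jacobians of genus $g<2q$. If $q>(5g+1)/6$, only finitely many curves of genus $g$ have such a factor. These are unconditional statements of Zilber--Pink type for the Torelli locus. We also show that every curve on a very general abelian variety of dimension $q$ with real multiplication by a field of degree $q$ has genus greater than $q^2/24$.
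\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $\mathcal M_g$ and $\A_g$ be the moduli spaces of smooth complex curves of genus $g$ and of principally polarized abelian varieties of dimension $g$. The \emph{Torelli locus} $\tor\subset\A_g$ is the closure of the set of Jacobians.

Coleman's conjecture predicts that, for $g$ large, only finitely many curves of genus $g$ have a Jacobian with complex multiplication (CM). By the Andr\'e--Oort theorem \cite{Ts1}, this is equivalent to Oort's conjecture that no special subvariety of positive dimension is generically contained in $\tor$. There are counterexamples for $g\leq 7$, see \cite{MO}.

De Jong and Zhang \cite{dJZ} excluded Hilbert modular varieties for $g>4$. Chai and Oort \cite{CO} used this and the Andr\'e--Oort statement to prove that only finitely many Jacobians of a given genus $g\geq4$ have CM by a \emph{Weyl} field. This is a CM field of degree $2g$ whose Galois group is the largest possible, namely $(\Z/2)^g\rtimes S_g$. The second fundamental form of the Torelli map was used in \cite{CFG} to bound the dimension of special subvarieties, and in \cite{FP} to exclude the bielliptic and bihyperelliptic loci. A recent preprint of Chen \cite{Che} gives a proof of the conjecture for $g\geq1000$.

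These results concern the whole Jacobian. In this paper we impose complex multiplication only on an isogeny factor of dimension $q$, and we assume nothing on its complement. This condition defines a countable union of special subvarieties of $\A_g$ of dimension $\binom{g-q+1}{2}$. Their points on $\tor$ need not be CM points, so the Andr\'e--Oort theorem does not apply. The problem belongs instead to the Zilber--Pink conjecture on unlikely intersections.

The closest results that we know are the following. Daw and Orr \cite{DO} treated points with a CM elliptic factor on curves in $\A_2$, under a degeneration hypothesis. Tsimerman \cite{Ts2}, extending work of Masser and Zannier \cite{MZ}, proved that for $q\geq4$ there \emph{exist} abelian varieties of dimension $q$ over $\Qb$ that are not factors of any Jacobian of genus $g<2q$. We prove a finiteness theorem of Chai--Oort type in the same range of genera.

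Call a CM field $K$ of degree $2q$ \emph{irreducible} if the torus $\{x\in K^*: x\bar x=1\}$ is simple over $\Q$. We say that an abelian variety of dimension $q$ has \emph{irreducible CM} if its endomorphism algebra contains such a field. Weyl fields are irreducible, and more examples are given in \S\ref{sub:cm}. By a \emph{factor} we always mean a factor up to isogeny.

We prove the following.

\begin{teo}\label{main}
Let $q\geq44$.

(1) Only finitely many isogeny classes of abelian varieties of dimension $q$ with irreducible CM are factors of Jacobians of genus $g<2q$.

(2) If $q>(5g+1)/6$, only finitely many curves of genus $g$ have a Jacobian with a factor of dimension $q$ with irreducible CM.
\end{teo}

The CM field, the degree of the isogeny and the complementary factor are all allowed to vary. Part (1) says that, outside finitely many isogeny classes, these CM abelian varieties contain no curve of geometric genus less than $2q$.

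The geometric ingredient is a version of the theorem of de Jong and Zhang for factors. Call a complex abelian variety of dimension $q$ a \emph{generic RM variety} if it is isogenous to the fibre over a point of a Hilbert modular variety of dimension $q$ that lies in no proper subvariety defined over $\Qb$. Such a variety is simple.

\begin{teo}\label{hilbert}
Let $q\geq2$ and $m=\lfloor q/2\rfloor$. If a generic RM variety of dimension $q$ is a factor of the Jacobian of a curve of genus $g$, then
\[
g\ \geq\ 1+\frac{m(m+3)}{6}\ >\ \frac{q^2}{24}.
\]
\end{teo}

For a very general point of $\A_q$ a quadratic bound is due to Pirola \cite{Pir}, and its order of magnitude agrees with a count of moduli. A Hilbert modular variety has only $q$ moduli, so that count gives nothing here. Our proof studies the dual graph of a degenerate curve at a cusp. Dual graphs at cusps were used for real multiplication in \cite{BM}, and for curves on abelian varieties in \cite{EGS}.

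The arithmetic ingredient holds for any subvariety of the Satake compactification $\A_g^*=\bigsqcup_{h\leq g}\A_h$. We write $J_y$ for the abelian variety given by a point $y\in\A_g^*$.

\begin{teo}\label{reduction}
Let $q\geq 2$ and $g<2q$, and let $Y\subset\A_g^*$ be a closed subvariety defined over $\Qb$. Assume that no generic RM variety of dimension $q$ is a factor of any $J_y$, $y\in Y$. Then only finitely many isogeny classes of abelian varieties of dimension $q$ with irreducible CM are factors of the $J_y$, $y\in Y$.
\end{teo}

This applies also to the Prym locus, see Corollary \ref{prym}. The proof follows the strategy of Pila and Zannier, in the form given to it by Habegger and Pila \cite{HP} and by Daw and Ren \cite{DR}. That strategy needs a lower bound for Galois orbits, which we obtain from the positivity of the Hodge bundle. The idea of deriving a height inequality from a generically positive curvature form comes from \cite{Hab,DGH}.

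We do not use the results of \cite{Che}. We also do not settle the Coleman--Oort conjecture in the remaining genera, and our method does not cover arbitrary CM fields.

The paper is organised as follows.

In Section \ref{sec:prel} we define rigid CM factors and state the results that we quote.

In Section \ref{sec:hilb} we prove Theorem \ref{hilbert}.

In Section \ref{sec:galois} we bound the height of a point with a rigid CM factor and deduce that its Galois orbit is large.

In Section \ref{sec:count} we show that infinitely many such points produce a Hilbert modular family of factors.

In Section \ref{sec:end} we remove the rigidity assumption and prove Theorems \ref{reduction} and \ref{main}.

\section{Notations and preliminary results}\label{sec:prel}

Except in Sections \ref{sec:hilb} and \ref{sec:end}, we fix integers with $2\leq q\leq g<2q$.

\subsection{Irreducible CM fields}\label{sub:cm}
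Let $K$ be a CM field of degree $2q$ and let $T$ be its norm one torus. Index the embeddings of $K$ by $\pm1,\dots,\pm q$, so that $i$ and $-i$ are complex conjugate. They give characters $e_i$ of $T$ with $e_{-i}=-e_i$, and $e_1,\dots,e_q$ is a basis of $X^*(T)$. The Galois group permutes the $e_i$ transitively. The field $K$ is irreducible if and only if $X^*(T)_\Q$ is an irreducible Galois module.

This holds when the Galois group contains all the sign changes $(\Z/2)^q$. It also holds when $q$ is an odd prime and $K$ has no imaginary quadratic subfield. Indeed, in that case an element of order $q$ splits $X^*(T)_\Q$ into irreducible pieces of dimensions $1$ and $q-1$, and a Galois stable line would give such a subfield.

If $A$ has irreducible CM by $K$, its Hodge group $\Hg(A)$ is a nontrivial subtorus of $T$. Hence $\Hg(A)=T$, the variety $A$ is simple, and $\End(A)_\Q=K$.

\subsection{Grassmann bundles and rigid factors}
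Let $\A$ be the fine moduli space of principally polarized abelian varieties of dimension $g$ with symplectic level $3$ structure. Let $E$ be its Hodge bundle, so that $E_y=H^{1,0}(J_y)$. Over the Siegel space $\mathfrak H_g$ we identify $H^1(J_\tau,\Q)$ with a fixed symplectic space $(H,\psi)$, and we view $E_\tau$ as a subspace of $H_\C$.

Let $\Gr_k\to\A$ be the bundle of $k$-dimensional subspaces of $E$. Its pullback to $\mathfrak H_g$ is the set of pairs $(\tau,W)$ with $W\subset E_\tau$. It carries the holomorphic map
\[
\pi(\tau,W)=W\in\operatorname{Gr}(k,H_\C).
\]
Locally on $\Gr_k$ the map $\pi$ is well defined up to $Sp(2g,\Z)$. Its differential is given by the Gauss--Manin connection, so it is algebraic and defined over $\Qb$.

Let $\mathcal F\subset\mathfrak H_g$ be a finite union of translates of Siegel's fundamental domain that surjects onto $\A$. The uniformization of the universal abelian variety over $\mathcal F$ is definable in $\R_{\rm an,exp}$ on a fundamental set \cite{PS}. Differentiating along the zero section, we see that the uniformization of $\Gr_k$ over $\mathcal F$ is definable too.

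Let $A\subset J_y$ be an abelian subvariety with complementary subvariety $B$. We have decompositions
\[
H^1(J_y,\Q)=H_A\oplus H_B,\qquad E_y=W_A\oplus W_B,
\]
where $W_A=H_A^{1,0}$ is the space of forms vanishing on $B$, and symmetrically for $W_B$. The first decomposition is orthogonal for $\psi$, and the second for the Hodge metric.

\begin{defn}
Let $Y\subset\A$ be a closed subvariety defined over a number field $k$. A factor $A$ of $J_y$, $y\in Y$, is \emph{rigid} if there is no algebraic curve in $Y$ through $y$ at all of whose points $A$ is a factor. We denote by $\Sigma=\Sigma(Y)$ the set of $y\in Y$ such that $J_y$ has a rigid factor of dimension $q$ with irreducible CM.
\end{defn}

Such a factor is simple and $2q>g$. So it is represented by a unique abelian subvariety $A\subset J_y$, and $\operatorname{Hom}(A,B)=0$.

\begin{lem}\label{isolated}
The set $\Sigma$ consists of algebraic points and is stable under $\operatorname{Gal}(\Qb/k)$. For $y\in\Sigma$, the point $(y,W_A)$ is isolated in its local $\pi$-fibre in $\Gr_q|_Y$.
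\end{lem}

\begin{proof}
The set $\{\tau: W_A\subset E_\tau\}$ is a copy of $\mathfrak H_{g-q}$. Its image in $\A$ is a special subvariety $S$, hence it is defined over $\Qb$. Since $A$ is a factor at every point of $S$, rigidity implies that $y$ is isolated in $Y\cap S$. So $y$ is algebraic, and the last assertion holds. Finally, the definition of $\Sigma$ is invariant under $\operatorname{Aut}(\C/k)$.
\end{proof}

\subsection{Heights and endomorphisms}\label{sub:heights}
Let $h_F$ be the stable Faltings height. For $y\in\A(\Qb)$ put
\[
h(y)=\max\{1,h_F(J_y)\},\qquad \delta(y)=[\Q(y):\Q].
\]
Let $D(y)$ be the discriminant of the lattice $\End(J_y)$ for the Rosati form $\|\alpha\|^2=\operatorname{tr}(\alpha\alpha^\dagger)$. We use the following three estimates, in which $c$ depends only on $g$, and $c_\varepsilon$ only on $q$ and $\varepsilon>0$.

\begin{enumerate}
\item[(H1)] $D(y)\leq c\,(\delta(y)h(y))^c$. This is the endomorphism estimate of Masser and W\"ustholz \cite{MW}.
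\item[(H2)] If $\tau$ is a period matrix of $J_y$ in Siegel's fundamental domain, its entries are at most $c\,\delta(y)h(y)$ in absolute value. This is Masser's matrix lemma, see \cite{Aut}.
\item[(H3)] If $A_0$ is simple of dimension $q$ with CM by $\mathcal O_K$, then $h_F(A_0)\leq c_\varepsilon|\operatorname{disc}K|^\varepsilon$. This is a consequence of the averaged Colmez formula \cite[\S3]{Ts1}.
\end{enumerate}

\subsection{Counting and functional transcendence}
The first statement below is \cite[Corollary 7.2]{HP}. The conclusion on $\beta(0)$ is contained in its proof, see \cite[Theorem 9.1]{DR}.

\begin{teo}[Habegger, Pila]\label{counting}
Let $\mathcal Z\subset\R^a\times\R^b$ be definable in $\R_{\rm an,exp}$, and let $n\geq1$ and $\varepsilon>0$. There is a constant $c$ with the following property. Let $R\geq1$, and let $\Xi\subset\mathcal Z$ consist of points whose first $a$ coordinates are algebraic, of degree at most $n$ and multiplicative height at most $R$. Assume that the projection of $\Xi$ to $\R^b$ has more than $cR^\varepsilon$ elements. Then there is a continuous path $\beta=(\beta_1,\beta_2):[0,1]\to\mathcal Z$ such that $\beta(0)\in\Xi$, the map $\beta_1$ is semialgebraic and is real analytic on $(0,1)$, and $\beta_2$ is not constant.
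\end{teo}

The second is the Ax--Schanuel theorem \cite[Theorem A]{BCFN}, in the case of a curve and a semisimple group.

\begin{teo}[Bl\'azquez-Sanz, Casale, Freitag, Nagloo]\label{axs}
Let $G$ be a connected semisimple complex group. Let $P\to X$ be an algebraic principal $G$-bundle over a smooth irreducible variety, with a flat connection whose horizontal leaves are Zariski dense. Let $\gamma$ be an irreducible analytic curve in a leaf, with Zariski dense projection to $X$. Then the Zariski closure of $\gamma$ in $P$ has dimension at least $\dim G+1$.
\end{teo}

\section{Generic RM varieties are not factors of Jacobians of low genus}\label{sec:hilb}

Let $\Gamma$ be a finite connected graph whose edges have real lengths $\ell_e>0$. On rational $1$-chains consider the real valued pairing
\[
\langle a,b\rangle=\sum_e\ell_e\,a_eb_e .
\]
We count the edges leaving larger and larger balls, as in the proof of a systolic inequality. The radius is measured by a rank over $\Q$.

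\begin{prop}\label{graph}
Assume that $H_1(\Gamma,\Q)=M\oplus M'$ with $\langle M,M'\rangle=0$ and $\dim M=q\geq2$. Assume also that $\langle a,b\rangle\neq0$ for all nonzero $a,b\in M$. Then $\Gamma$ has at least $m(m+3)/2$ edges, where $m=\lfloor q/2\rfloor$.
\end{prop}

\begin{proof}
To a chain $b$ we attach the $\Q$-linear map $x(b)=\langle b,\cdot\rangle:M\to\R$. We call its rank over $\Q$ the rank of $b$. The rank is subadditive, and an edge has rank at most $1$. By the hypotheses,
\begin{equation}\label{gap}
\text{a cycle has rank $0$ or rank $q$.}
\end{equation}

Fix a vertex $o$. For $0\leq k\leq m-1$, let $V_k$ be the set of endpoints of the paths from $o$ all of whose initial segments have rank at most $k$. Two such paths with the same endpoint $p$ differ by a cycle of rank at most $2k<q$. By \eqref{gap} they define the same map $x_p:M\to\R$.

Let $e$ be an edge oriented from $p\in V_k$ to a vertex $p'$. If $p'\in V_k$, we call $e$ \emph{inner}. In this case $x_p+x(e)-x_{p'}$ comes from a cycle and has rank at most $2k+1<q$, so
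\begin{equation}\label{potential}
x_{p'}(a)-x_p(a)=\ell_ea_e\qquad\text{for all }a\in M .
\end{equation}
If $p'\notin V_k$, then $x_p+x(e)$ has rank exactly $k+1$. Let $\partial_k$ be the set of edges of this second kind, oriented away from $V_k$. For $k<m-1$ both ends of an edge of $\partial_k$ lie in $V_{k+1}$. Hence $\partial_0,\dots,\partial_{m-1}$ are pairwise disjoint.

We claim that $|\partial_k|\geq k+2$. Let $a\in M$. Since $a$ is a cycle, its coefficients on the edges leaving any vertex $p$ add up to zero. We sum these relations over $p\in V_k$, first as they stand and then multiplied by $x_p(a)$. Using \eqref{potential}, we get
\begin{equation}\label{green}
\sum_{e\in\partial_k}a_e=0,\qquad
\sum_{e\in\partial_k}x_{p(e)}(a)\,a_e=\sum_{e\ \text{inner}}\ell_ea_e^2 ,
\end{equation}
where $p(e)$ is the origin of $e$.

Let $M_k\subset M$ be the subspace where $a_e=0$ for all $e\in\partial_k$. By the second identity, an element $a\in M_k$ vanishes on every inner edge. Thus $x_p(a)=0$ for all $p\in V_k$. If $\partial_k$ were empty, all edges would be inner and we would get $M=M_k=0$. So there is an edge $e\in\partial_k$. The map $x_{p(e)}+x(e)$ has rank $k+1$ and vanishes on $M_k$, hence $\operatorname{codim}M_k\geq k+1$. By the first identity in \eqref{green}, $\operatorname{codim}M_k\leq|\partial_k|-1$. This proves the claim.

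Therefore $\Gamma$ has at least $\sum_{k=0}^{m-1}(k+2)=m(m+3)/2$ edges.
\end{proof}

\begin{proof}[Proof of Theorem \ref{hilbert}]
Let $A$ be a generic RM variety that is a factor of the Jacobian $J$ of a curve $C$ of genus $g$. Up to isogeny, $A$ is given by an embedding $\Qb(S)\subset\C$, where $S$ is a Hilbert modular variety with level structure for a totally real field $F$ of degree $q$.

We recall the shape of the universal family at a zero-dimensional stratum of a smooth toroidal compactification of $S$ \cite{Rap}. There are a lattice $\Lambda\subset F$ and monomials $t^\lambda$, $\lambda\in\Lambda$, such that the completed local ring is $\Qb[[t^{\lambda_1},\dots,t^{\lambda_q}]]$ for a basis $\lambda_1,\dots,\lambda_q$ of $\Lambda$. The family is the quotient of a split torus of dimension $q$ by a lattice of periods. The characters and the periods are indexed by fractional ideals of $F$, and the character $a$ takes the value $t^{ab}$ on the period $b$.

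Choose an injective $\Q$-linear map $\varphi:F\to\R$ with all $\varphi(\lambda_i)>0$. It defines a monomial valuation with $v(t^\lambda)=\varphi(\lambda)$. Restrict $v$ to $\Qb(S)$, extend it to a real valuation of $\C$, and complete. Over this complete algebraically closed field $A$ is totally degenerate. Its monodromy pairing between characters and periods is $(a,b)\mapsto\varphi(ab)$, which is nonzero whenever $a,b\neq0$.

Let $\Gamma$ be the dual graph of the stable reduction of $C$, where the length of an edge is the valuation of the smoothing parameter of the node. The character group of the toric part of $J$ is $H_1(\Gamma,\Z)$, and the monodromy pairing is $\langle\,,\rangle$, see \cite{BR}. Character groups and monodromy pairings are functorial \cite{BL}. So the decomposition of $J$ up to isogeny into $A$ and its complement gives an orthogonal decomposition $H_1(\Gamma,\Q)=M\oplus M'$, with $M$ as in Proposition \ref{graph}.

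A stable curve has at most $3g-3$ nodes. Hence
\[
3g-3\ \geq\ \frac{m(m+3)}2\ \geq\ \frac{(q-1)(q+5)}8\ >\ \frac{q^2}8 .\qedhere
\]
\end{proof}

\section{Points with a rigid CM factor have large Galois orbits}\label{sec:galois}

In this section and the next we fix $Y\subset\A$ and write $\Sigma=\Sigma(Y)$. The letter $c$ denotes constants that are independent of $y\in\Sigma$ and may change from line to line. For $y\in\Sigma$ let $d=h^0(A,\Theta|_A)$ be the degree of the polarization induced on $A\subset J_y$.

\begin{prop}\label{height}
For all $y\in\Sigma$ we have $h(y)\leq c\,\big(\max\{1,h_F(A)\}+\log d\big)$.
\end{prop}

\begin{proof}
On $\Gr_{g-q}$ consider the tautological subbundle $W'\subset E$ and the quotient $Q=E/W'$, with the metrics induced by the Hodge metric. To $y\in\Sigma$ we attach the point $(y,W_B)\in\Gr_{g-q}|_Y$.

Let $Z\subset\Gr_{g-q}|_Y$ be an irreducible closed subvariety over $\Qb$, of positive dimension, that contains one of these points. By Noetherian induction, it is enough to prove the inequality for the points lying in some nonempty Zariski open subset of $Z$.

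\emph{Step 1. The curvature of $\det Q$ is semipositive, and it is positive at some smooth point of $Z$.}

Let $W\subset E$ be the orthogonal complement of $W'$. Let $\theta$ be the Higgs field of $E$, and $\sigma$ the second fundamental form of $W'\subset E$. By the curvature formulas for the Hodge bundle and for a quotient bundle, the curvature form $\omega$ of $\det Q$ satisfies, up to a positive constant,
\[
\omega(v,\bar v)=\|\theta_v|_W\|^2+\|\sigma_v\|^2\geq0 .
\]

Suppose that $\omega$ is degenerate at every smooth point of $Z$. As $\omega$ is real analytic, it has constant rank on a dense open subset. There its kernel is an integrable complex distribution, because $\omega$ is closed and of type $(1,1)$. So through each point of this subset passes a holomorphic disc on which $\sigma=0$ and $\theta|_W=0$.

The first condition says that $W'$, and hence $W$, is parallel for the Chern connection of $E$. The second then says that $W$ is flat for the Gauss--Manin connection. Thus $(y,W)$ is not isolated in its local $\pi$-fibre in $\Gr_q|_Y$.

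Taking orthogonal complements is a homeomorphism $\Gr_{g-q}\to\Gr_q$, and the dimension of the fibres of $\pi$ is upper semicontinuous. So the same conclusion holds at every point of $Z$. At a point $(y,W_B)$ with $y\in\Sigma$ we have $W=W_A$, and this contradicts Lemma \ref{isolated}.

\emph{Step 2. The line bundle $\det Q$ is big on the closure of $Z$.}

Take a smooth projective toroidal compactification of $\A$. The bundle $E$ extends to it, and so do $\Gr_{g-q}$ and $Q$. The Hodge metric and its dual are bounded, relative to smooth metrics, by powers of the logarithm of a local equation of the boundary \cite{Mum}. The same is then true for the metric of $\det Q$.

Let $\overline Z$ be the closure of $Z$. On a resolution of $\overline Z$, the local weights of $\det Q$ are plurisubharmonic off the boundary and have at most $\log\log$ growth. So they extend as plurisubharmonic functions. The resulting positive current is smooth and strictly positive on an open set. By \cite[Theorem 1.2]{Bou}, $\det Q$ is big on $\overline Z$.

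Let $h_0\geq2$ be an ample Weil height on the compactified Grassmann bundle, and let $h_{\det Q}$ be a Weil height for $\det Q$. A multiple of a big divisor is the sum of an ample and an effective divisor. So on a nonempty Zariski open subset of $Z$ we have
\begin{equation}\label{big}
h_0\leq c\,h_{\det Q}+c .
\end{equation}

\emph{Step 3. Comparison with Faltings heights.}

Let $z=(y,W')$ be defined over a number field over which $J_y$ is semistable. Let $\hat h(z)$ be the normalized Arakelov degree of the image in $Q_z$ of the invariant differentials of the N\'eron model, with the quotient Hodge metrics. This is the height attached to the integral model of $\det Q$ given by \cite{FC} and to a metric with logarithmic singularities. Faltings' comparison for such metrics \cite[V.4]{FC}, applied to $\det Q$ and to $\det E$, gives
\[
|\hat h(z)-h_{\det Q}(z)|\leq c\log h_0(z),\qquad h(y)\leq c\,h_0(z).
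\]
Where \eqref{big} holds, it follows that $h(y)\leq c\max\{1,\hat h(z)\}$.

Now let $z=(y,W_B)$, so that $Q_z=H^0(A,\Omega^1_A)$. By the N\'eron mapping property, the lattice defining $\hat h(z)$ is contained in the lattice defining $h_F(A)$. The quotient metric is dual to the Riemann form of $\Theta|_A$, for which $A$ has volume $d$. So the Faltings norm on $\det Q_z$ is a constant multiple of $\sqrt d$ times the quotient norm. Therefore
\[
\hat h(z)\leq h_F(A)+\tfrac12\log d+c,
\]
and the proposition follows.
\end{proof}

\begin{prop}\label{orbits}
Let $y\in\Sigma$ and $\delta=\delta(y)$. Then $h(y)\leq c\,\delta^c$. Moreover, if $\tau\in\mathcal F$ lies over $y$, the point $W_A\in\operatorname{Gr}(q,H_\C)$ is algebraic, of degree at most $c$ and of multiplicative height at most $c\,\delta^c$.
\end{prop}

\begin{proof}
Put $D=D(y)$. Nonzero endomorphisms have norm at least $1$. So by Minkowski's second theorem, $\End(J_y)$ has a basis of elements of norm at most $cD^{1/2}$. The structure constants in this basis are at most $cD^c$. By Cramer's rule, the centre $L$ of $\End(J_y)_\Q$ has a $\Q$-basis of endomorphisms of norm at most $cD^c$.

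Some integral combination $\zeta$ of this basis, with coefficients bounded in terms of $g$, separates the homomorphisms $L\to\C$. Thus
\[
L=\Q[\zeta],\qquad\|\zeta\|\leq cD^c,\qquad N:=|\operatorname{disc}\Z[\zeta]|\leq cD^c .
\]

Since $\operatorname{Hom}(A,B)=0$, the field $K=\End(A)_\Q$ is a direct factor of $L$. Hence $|\operatorname{disc}K|\leq N$ and $N(\mathcal O_K\times0)\subset\Z[\zeta]$. In particular some endomorphism of $J_y$ acts as $N$ on $A$ and as $0$ on $B$. So the group $A\cap B$, which has order $d^2$, is killed by $N$, and $d\leq N^q$.

Also $N\mathcal O_K\subset\End(A)$, so $A$ has an isogeny of degree at most $N^{2q}$ onto a variety with CM by $\mathcal O_K$. By (H3),
\[
h_F(A)\leq c_\varepsilon N^\varepsilon+q\log N .
\]
Proposition \ref{height} now gives $h(y)\leq c'_\varepsilon D^\varepsilon$ for every $\varepsilon>0$. Inserting this in (H1) with $\varepsilon$ small, we obtain $D\leq c\,\delta^c$. Hence $h(y)\leq c\,\delta^c$.

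By (H2), the Gram matrix of the Riemann form in the symplectic basis given by $\tau$ has entries at most $c\,\delta^c$, and so does its inverse. The Rosati norm is the Hilbert--Schmidt norm for this form. So $\zeta$ acts on $H$ by an integral matrix with entries at most $c\,\delta^c$. Its eigenvalues on $H_A$ are simple and do not occur on $H_B$, and $W_A$ is the sum of $q$ of the corresponding eigenlines. The last assertion follows.
\end{proof}

\section{Infinitely many rigid CM factors give a generic RM factor}\label{sec:count}

\begin{teo}\label{rigid}
If $\Sigma$ is infinite, then a generic RM variety of dimension $q$ is a factor of $J_y$ for some $y\in Y$.
\end{teo}

We assume from now on that $\Sigma$ is infinite. For $y\in\Sigma$ put $z_y=(y,W_A)\in\Gr_q|_Y$. Let $Z$ be an irreducible component of positive dimension of the Zariski closure of these points. By Lemma \ref{isolated}, the map $\pi$ has maximal rank on $Z$ generically. So there is a smooth nonempty Zariski open subset $U\subset Z$ on which $\pi$ is an immersion.

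Enlarging $k$, we may assume that $U$ is defined over $k$. We denote by $\widetilde U\subset\widetilde Z$ the preimages of $U$ and $Z$ over $\mathfrak H_g$.

\begin{lem}\label{curve}
There are a point $(\tau_0,W_0)\in\widetilde U$ lying over some $z_y$, $y\in\Sigma$, and an irreducible germ of analytic curve $\gamma\subset\widetilde U$ at this point, such that $\tau$ is not constant on $\gamma$ and $\pi(\gamma)$ lies in an irreducible algebraic curve $\Delta\subset\operatorname{Gr}(q,H_\C)$.
\end{lem}

\begin{proof}
Infinitely many $z_y$ lie in $U$. Their degrees $\delta(y)$ are unbounded, by Proposition \ref{orbits} and Northcott's theorem. The conjugates of $z_y$ over $k$ lie in $U$ and come from points of $\Sigma$. They give at least $\delta(y)/[k:\Q]$ points, with distinct $\tau$, of the definable set
\[
\mathcal Z=\{(W,\tau):\ \tau\in\mathcal F,\ (\tau,W)\in\widetilde U\}.
\]
At these points $W$ has bounded degree and height at most $c\,\delta(y)^c$. A fixed proportion of them lie in one standard affine chart of the Grassmannian.

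For $\delta(y)$ large, Theorem \ref{counting} gives a path $(W(s),\tau(s))$ in $\mathcal Z$ that starts at one of these points $(W_0,\tau_0)$. The map $\tau(s)$ is not constant. Since $\pi$ is locally injective on $\widetilde U$, neither is $W(s)$. As $W(s)$ is semialgebraic and real analytic on $(0,1)$, the Zariski closure of its image is an irreducible complex curve $\Delta$.

We check that $\tau(s)$ is not constant near $s=0$. Otherwise let $[0,s_1]$ be the largest interval on which $\tau(s)=\tau_0$, so that $0<s_1<1$. The set $W([0,s_1])$ is infinite, hence $\{\tau_0\}\times\Delta\subset\widetilde Z$. For $s$ near $s_1$, the points $(\tau_0,W(s))$ and $(\tau(s),W(s))$ both lie in $\widetilde U$ near $(\tau_0,W(s_1))$, and they have the same image under $\pi$. So they coincide, against the choice of $s_1$.

The analytic set $\widetilde U\cap\pi^{-1}(\Delta)$ has dimension at most one and contains the path. We take for $\gamma$ one of its branches at $(\tau_0,W_0)$ on which $\tau$ is not constant.
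\end{proof}

Write $J=J_{\tau_0}$, and let $A\subset J$ be its CM factor, so that $W_0=W_A$. Let $X\subset U$ be the Zariski closure of the image of $\gamma$. Let $\widetilde X\subset\widetilde U$ be an irreducible analytic component of its preimage that contains $\gamma$.

Let $G\subset Sp(H)$ be the connected algebraic monodromy group of the smooth locus of $X$, computed on $\widetilde X$. It is a semisimple $\Q$-group, normal in the generic Mumford--Tate group of $\widetilde X$ \cite{And}. In particular $\Hg(J)$ normalizes $G$. Moreover the projection of $\widetilde X$ to $\mathfrak H_g$ lies in the orbit $G(\R)^+\tau_0$ \cite[\S3]{Moo}.

\begin{lem}\label{orbit}
For every $u\in G(\C)$ close to the identity there is a point $\tau$ over $Y$ with $uW_0\subset E_\tau$.
\end{lem}

\begin{proof}
Let $O$ be the Zariski closure of $G(\C)\cdot\Delta$. It is irreducible and $G$-stable. We show that $\pi(\widetilde X)\subset O$ and that $\dim X\geq\dim O$.

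Let $X'$ be a connected finite \'etale cover of the smooth locus of $X$ on which the monodromy lies in $G$. In the frame bundle of the de Rham cohomology over $X'$, let $P$ be the Zariski closure of the flat frame given by $\widetilde X$. The Gauss--Manin connection has regular singularities, so $P$ is a principal $G$-bundle with Zariski dense leaves. Expressing the tautological subspace in a frame gives an algebraic $G$-equivariant map
\[
\Pi:P\to\operatorname{Gr}(q,H_\C),
\]
which equals $\pi$ on the given leaf.

A small disc in $\gamma$ lifts to this leaf. Let $V\subset P$ be the Zariski closure of the lift. Then $V$ dominates $X'$ and $\Pi(V)$ is dense in $\Delta$. So $V\cdot G$ is dense in $P$, and $\Pi(P)$ is a dense subset of $O$. In particular $\pi(\widetilde X)\subset O$.

On a dense $G$-stable open subset of $P$, the fibres of $\Pi$ have dimension $\dim X+\dim G-\dim O$. This open subset meets $V$. By Theorem \ref{axs} we have $\dim V\geq\dim G+1$, so the fibres of $\Pi|_V$ have dimension at least $\dim G$. Therefore $\dim X\geq\dim O$.

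Since $\pi$ is an immersion on $\widetilde U$, it maps the germ of $\widetilde X$ at $(\tau_0,W_0)$ onto a union of local branches of $O$ at $W_0$. The group $G(\C)$ acts on the normalization of $O$. So each of these branches contains $uW_0$ for $u$ close to the identity.
\end{proof}

Let $K=\End(A)_\Q$, and let $F$ be its maximal totally real subfield. Then $H_A$ has dimension $2$ over $F$. We let $G_F=\operatorname{Res}_{F/\Q}SL_F(H_A)$ act trivially on $H_B$.

\begin{lem}\label{roots}
The group $G$ contains $G_F$.
\end{lem}

\begin{proof}
Let $T=\Hg(A)$. The group $\Hg(J)\subset T\times\Hg(B)$ surjects onto both factors. As $T$ is simple, $\Hg(J)\cap(T\times1)$ is finite or equal to $T\times 1$. In the first case, Goursat's lemma would make a torus of dimension $q$ a quotient of $\Hg(B)$, whose rank is at most $g-q<q$. So $T\times1\subset\Hg(J)$, and $T$ normalizes $\lie=\operatorname{Lie}G_\C$.

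Choose a basis $a_i$, $i=\pm1,\dots,\pm q$, of $H_{A,\C}$ such that $a_i$ has weight $e_i$. The space $W_0$ is spanned by $q$ of these vectors. Identify $\mathfrak{sp}(H_\C)$ with $S^2H_\C$. The weight spaces of $T$ of nonzero weight are
\[
\C\,a_ia_j\ \text{ of weight }e_i+e_j\quad(j\neq-i),\qquad a_i\cdot H_{B,\C}\ \text{ of weight }e_i .
\]
The set of weights of $\lie$ is Galois stable.

It contains a nonzero weight. Otherwise $G$ would commute with $T$, and so it would fix $W_0$. Then $W_0\subset E_\tau$ for every $\tau\in G(\R)^+\tau_0$, and in particular along $\gamma$. This contradicts Lemma \ref{isolated}.

Let $\Phi$ be the set of weights of $\lie$ of the form $e_i+e_j$ with $j\neq-i$. We claim that $\Phi\neq\emptyset$. Suppose not. Then, by Galois transitivity, each $e_i$ is a weight, with weight space $a_i\cdot B_i$ for some nonzero $B_i\subset H_{B,\C}$. For $j\neq-i$ we have
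\[
[a_ib,a_jb']=\pm\psi(b,b')\,a_ia_j ,
\]
hence $\psi(B_i,B_j)=0$. The trace form is nondegenerate on the semisimple algebra $\lie$, so it pairs $a_i\cdot B_i$ and $a_{-i}\cdot B_{-i}$ perfectly. On these spaces it is a nonzero multiple of $\psi(b,b')$. We can therefore choose vectors $b_i\in B_i$ such that $\psi(b_i,b_j)\neq0$ exactly when $j=-i$. These $2q$ vectors are linearly independent, whereas $\dim H_B=2(g-q)<2q$. This proves the claim.

Thus $\Phi$ is a nonempty, closed and symmetric subset of the root system $C_q$. It is Galois stable and $K$ is irreducible, so $\Phi$ spans $X^*(T)_\Q$.

Suppose that $\Phi$ contains no long root $2e_i$. Write $i\sim j$ if $i=j$ or $e_i-e_j\in\Phi$. Since $\Phi$ is closed and symmetric, this is an equivalence relation. It is compatible with $i\mapsto-i$, and $i\not\sim-i$ for all $i$. Fix an equivalence class $I$. Consider the linear form that takes the value $1$ on $e_i$ for $i\in I$, the value $-1$ for $i\in-I$, and the value $0$ otherwise. It is nonzero and it vanishes on $\Phi$, which is a contradiction.

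So $\Phi$ contains one long root, and by Galois transitivity it contains all of them. The elements $a_i^2$ generate the Lie algebra of $G_{F,\C}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rigid}]
Let $u\in G_F(\R)$ be close to the identity. By Lemmas \ref{orbit} and \ref{roots}, there is a point $\tau$ over $Y$ with $uW_0\subset E_\tau$. Since $H_{A,\C}=uW_0\oplus\overline{uW_0}$, the rational subspace $H_A$ is a Hodge substructure of $H^1(J_\tau,\Q)$, with $(1,0)$-part $uW_0$.

As $u$ varies, these Hodge structures fill an open subset of $G_F(\R)\cdot W_0\cong\mathfrak H_1^q$. This domain uniformizes a Hilbert modular variety for $F$. An open subset of it is not covered by the preimages of the countably many proper subvarieties defined over $\Qb$. So one of the factors obtained is a generic RM variety.
\end{proof}

\section{CM factors on the Torelli and Prym loci}\label{sec:end}

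\begin{proof}[Proof of Theorem \ref{reduction}]
We argue by induction on $\dim Y$, the case $\dim Y=0$ being clear. We may assume that $Y$ is irreducible. Let $\A_h$, $h\leq g$, be the stratum containing its generic point, and put $Y^0=Y\cap\A_h$. If $h<q$ there is nothing to prove. Choose a hyperplane section $Y'\subsetneq Y$ defined over $\Qb$. By induction, only finitely many of the isogeny classes in question occur on $Y'$ and on $Y\setminus Y^0$.

Apply Theorem \ref{rigid} in dimension $h$ to the preimage of $Y^0$ at level $3$. It shows that only finitely many points of $Y^0$ have a rigid factor of dimension $q$ with irreducible CM.

It remains to consider a factor $A$ that is not rigid. Then $A$ is a factor at all points of a curve in $Y^0$. Homomorphisms of abelian varieties form countably many algebraic families. So, after a finite base change, the constant variety $A$ is a factor of the generic fibre over this curve. As $A$ has good reduction everywhere, it is a factor of the abelian part of every semistable reduction of that fibre. These abelian parts are the points of the closure of the curve in $\A_g^*$ \cite[V.2]{FC}. The closure is complete, so it meets $Y'$. Hence $A$ occurs on $Y'$.
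\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $g<2q$, and let $Y$ be the closure of $\tor$ in $\A_g^*$. Its points are products of Jacobians of curves of genus at most $g$. Since $q\geq44$, we have $m=\lfloor q/2\rfloor\geq22$, and so
\[
1+\frac{m(m+3)}6\ >\ 4m+1\ \geq\ 2q-1\ \geq\ g .
\]
A generic RM variety is simple. So by Theorem \ref{hilbert}, none of dimension $q$ is a factor of any $J_y$, $y\in Y$. Part (1) now follows from Theorem \ref{reduction}.

For part (2) we may assume $q\leq g$, and we note that $g<2q$. Suppose that a CM factor of dimension $q$ of the Jacobian of a smooth curve is not rigid in $\tor$. After a finite base change we get a non-isotrivial family of curves of genus $g$ whose Jacobians have a constant factor of dimension $q$. Xiao's inequality \cite{Xiao} then gives $q\leq(5g+1)/6$, against the assumption. So all the factors in question are rigid. By Theorem \ref{rigid} they occur at finitely many points of $\tor$, and we conclude by Torelli's theorem.
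\end{proof}

Since the bound of Theorem \ref{hilbert} is quadratic, the argument also covers Prym varieties.

\begin{cor}\label{prym}
Let $q\geq96$. Only finitely many isogeny classes of abelian varieties of dimension $q$ with irreducible CM are factors of Prym varieties of dimension $p<2q$ of \'etale double covers.
\end{cor}

\begin{proof}
Let $Y$ be the closure of the Prym locus in $\A_p^*$. The covering curves have genus $2p+1<4q\leq q^2/24$. By stable reduction, every $J_y$ with $y\in Y$ is a factor of a product of Jacobians of genus at most $2p+1$. So Theorems \ref{hilbert} and \ref{reduction} apply.
\end{proof}

\begin{remark}
The condition $g<2q$ is essential in the proof of Lemma \ref{roots}. For $g\geq2q$ that proof no longer excludes unitary or quaternionic groups over $F$. The corresponding Shimura varieties can be compact, and then the method of Section \ref{sec:hilb} does not apply to them.
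\end{remark}

\end{document}
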